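\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Bir}{\mathsf{Bir}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\EL}{\mathsf{EL}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Base}{\mathrm{Base}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pts}{\mathcal{P}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\dist}{\mathsf{d}}

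\begin{document}

\title{Cubical rigidity of the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kk$ be an algebraically closed field. We prove that when the Cremona group $\Bir(\PP^2_\kk)$ acts on a finite dimensional CAT(0) cube complex, or on a complete median space of finite rank, all its finitely generated subgroups have bounded orbits. In arbitrary dimension, we show that the blow-up complex of Lonjou and Urech dominates every cubical action in which $\PGL_3(\kk)$ has bounded orbits. The proofs rest on the symmetries of the quintic del Pezzo surface and on a version of the Noether--Castelnuovo theorem with a marked point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Cremona group and cube complexes}

Throughout, $\kk$ is an algebraically closed field of any characteristic. We write $G=\Bir(\PP^2_\kk)$ for the Cremona group and $H=\PGL_3(\kk)$ for its subgroup of linear maps. By the theorem of Noether and Castelnuovo, $G$ is generated by $H$ and the involution
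\[
\sigma[x:y:z]=[yz:zx:xy].
\]

Much of what is known about $G$ comes from two non positively curved spaces, both obtained by considering all blow-ups of the plane at once. The first is the hyperbolic space of Picard--Manin classes, which leads to the Tits alternative and to the non simplicity of $G$ (see \cite{Can,CL}). The second is the blow-up complex of Lonjou and Urech, a CAT(0) cube complex which governs regularization problems (see \cite{LU,Lon}, and \cite{CC} for a related construction). Both are infinite dimensional. Since a large part of the theory of cube complexes requires a bound on the dimension, one would like to know whether $G$ has an interesting action on a finite dimensional cube complex. We show that it has none.

\begin{mainthm}
Assume that $\Bir(\PP^2_\kk)$ acts by isometries on a complete median space $X$ of finite rank. Then each of its finitely generated subgroups has bounded orbits, and fixes a point if $X$ is connected.
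\end{mainthm}

A CAT(0) cube complex of dimension $n$, with its $\ell^1$ metric, is a complete and connected median space of rank $n$. So is a product of $n$ complete, non trivial real trees. For one real tree the Main Theorem is due to Cornulier \cite[Appendix A]{CL}. As far as we know the problem was open in all higher dimensions, already for square complexes.

\begin{rem}{\bf a.--}
The conclusion cannot be improved to a global fixed point. As Cornulier observes, writing $\kk$ as an increasing union of proper subfields gives an action of $G$ on a tree with no fixed point.

\noindent{\bf b.--}
The statement is false over many non closed fields \cite{LZ}, and for $\Bir(\PP^n_\C)$ with $n\geq 3$ \cite{BLZ}. Indeed these groups surject onto non trivial free products.

\noindent{\bf c.--}
Other groups are known to have interesting cubical actions in large or infinite dimension only; see \cite{Gen} and the references therein.
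\end{rem}

\subsection{Cube complexes of arbitrary dimension}

Let $\Base(f)$ be the set of base points of $f\in G$, infinitely near points included, and let $b(f)$ be its cardinality. In the blow-up complex, $f$ moves the vertex $\PP^2_\kk$ at combinatorial distance $2b(f)$ (see \cite{LU}). Our second result says that, up to a multiplicative constant, no complex does better.

\begin{thmA}
Let $G$ act on a CAT(0) cube complex $X$, of any dimension, and assume that $H$ fixes a vertex. There exist a vertex $o$ and an integer $r\geq 0$ with the following properties.
\begin{enumerate}
\item The combinatorial distance satisfies $\dist(o,fo)\leq 2r\,b(f)$ for all $f\in G$, with equality for $f=\sigma$.
\item If a subgroup of $G$ is birationally conjugate to a group of automorphisms of a smooth projective surface, its orbits in $X$ are bounded.
\item If $r>0$, then $o$ is a vertex of an infinite dimensional cube, whose directions are permuted by $H$ like the points of $\PP^2(\kk)$.
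\end{enumerate}
\end{thmA}

A group with bounded orbits fixes a vertex of the cubical subdivision \cite{Ger}. So the hypothesis amounts to the boundedness of $H$; we discuss it in \S\ref{par:hyp}.

Lonjou and Urech proved that the bounded subgroups for the blow-up complex are exactly those of assertion (2). Hence these subgroups are characterized by a fixed point property in all the complexes of Theorem~A. They include the automorphisms of Coble surfaces that Cantat and Lamy use to produce normal subgroups \cite{CL}. Such maps are hyperbolic on the Picard--Manin space, but elliptic on all these complexes.

\subsection{Cocycles and marked points}

Theorem~A comes from a classification of cocycles. The group $G$ acts on the set $\Pts$ of all points, proper or infinitely near, of all birational models of the plane which are isomorphic to $\PP^2_\kk$ (see \S\ref{par:models}). If $\Omega$ is a $G$-set and $\Lambda$ an abelian group, we denote by $\Lambda[\Omega]$ the $G$-module of finitely supported functions $\Omega\to\Lambda$.

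\begin{thmB}
Let $c\colon G\to\Lambda[\Omega]$ vanish on $H$ and satisfy $c(fg)=c(f)+fc(g)$. There exist an equivariant map $\varphi\colon\Pts\to\Lambda[\Omega]$ and an $H$-invariant element $w\in\Lambda[\Omega]$ such that, for all $f\in G$,
\[
c(f)=\sum_{p\in\Base(f^{-1})}\varphi(p)\;-\sum_{p\in\Base(f)}f\varphi(p)\;+\;w-fw .
\]
Conversely, every such formula defines a cocycle vanishing on $H$.
\end{thmB}

To construct $\varphi$ we need generators for the stabilizer of a point.

\begin{thmC}
Let $p=[1:1:1]$. The group of Cremona transformations that fix $p$ and are local isomorphisms at $p$ is generated by $\sigma$ and the linear maps fixing $p$.
\end{thmC}

The closest earlier statement that we know of is due to Hed\'en and Zimmermann \cite{HZ}, and concerns transformations preserving a line.

\subsection{Description of the paper}

The quintic del Pezzo surface has five contractions to the plane, permuted by the symmetric group $\Sym_5$ (Section~\ref{sec:planes}). They give five points in the space $X$. A wall that separates one of these points from the four others disappears after a change of base point. A wall that separates two from three is attached to a point of the plane, and crosses its translates under $H$. This proves the Main Theorem (Section~\ref{sec:median}). Two ingredients are borrowed from Cornulier's argument for trees: the use of Property (T), and the fact that a torus fixes both a base point and its image under~$\sigma$.

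Theorem~C is proved in Section~\ref{sec:noether}, and Theorems A and B in Section~\ref{sec:cocycles}. Section~\ref{sec:complements} deals with locally finite complexes and with the hypothesis of Theorem~A.

\part{Five planes and median spaces}

\section{Planes and quintets}\label{sec:planes}

\subsection{Models and points}\label{par:models}

A {\bf model} is a smooth projective surface $S$ with a birational map $\pi\colon S\dashrightarrow\PP^2_\kk$, up to isomorphisms compatible with $\pi$. The group $G$ acts on models by $g(S,\pi)=(S,g\circ\pi)$, and we identify $\Aut(S)$ with the stabilizer of $S$. Any two models are related by a canonical birational map.

A {\bf plane} is a model isomorphic to $\PP^2_\kk$. The planes form a single orbit, and the stabilizer of $\Pi_0=(\PP^2_\kk,\mathrm{id})$ is $H$.

A {\bf point} is a closed point of a model. We identify $p\in S$ and $p'\in S'$ if $S\dashrightarrow S'$ is a local isomorphism at $p$ which maps $p$ to $p'$. A point $p\in S'$ {\bf lies over} $S$ if $S'\dashrightarrow S$ is regular at $p$. Thus the set $\B(S)$ of points lying over $S$ consists of the proper and infinitely near points of $S$. Blowing up $x\in S$ removes the single element $x$ from $\B(S)$. The set of base points of $S\dashrightarrow S'$ is the finite set $\B(S)\setminus\B(S')$. In particular
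\begin{equation}\label{eq:base}
\B(\Pi_0)\setminus\B(f\Pi_0)=\Base(f^{-1}),\qquad
\B(f\Pi_0)\setminus\B(\Pi_0)=f\,\Base(f).
\end{equation}
These two sets have the same cardinality, namely the Picard number of the minimal resolution of $f$ minus one. We let $\Pts$ be the union of the sets $\B(\Pi)$ over all planes $\Pi$.

Given three non collinear points $x,y,z$ of a plane $\Pi$, denote by $\Pi[x,y,z]$ the plane obtained by blowing them up and contracting the three sides of the triangle $xyz$. We say that $\Pi$ and $\Pi[x,y,z]$ are {\bf neighbors}; this relation is symmetric. The Noether--Castelnuovo theorem says that any two planes are joined by a chain of neighbors.

\subsection{The quintic del Pezzo surface}

Let $Z$ be a model obtained by blowing up four points of a plane in general position, that is, with no three on a line. Its ten $(-1)$-curves can be labelled $L_{ij}=L_{ji}$ by the pairs in $\{0,\dots,4\}$, so that two distinct curves meet if and only if their labels are disjoint. Contracting the four curves $L_{ij}$, $j\neq i$, gives a plane $\Pi_i$ and four points $a_{ij}\in\Pi_i$ in general position. We call the family of these five planes a {\bf quintet}. If $\{i,j,k,l,m\}=\{0,\dots,4\}$, then
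\begin{equation}\label{eq:quintet}
\Pi_j=\Pi_i[a_{ik},a_{il},a_{im}]\qquad\text{and}\qquad a_{ij}=a_{ji}\ \text{ in }\Pts .
\end{equation}
In particular:

\begin{lem}\label{lem:triangle}
If $x,y,z,t\in\Pi$ are in general position, then $\Pi[x,y,z]$ and $\Pi[x,y,t]$ are neighbors.
\end{lem}

The {\bf standard quintet} is defined by the plane $\Pi_0=\PP^2_\kk$ and the points
\[
a_1=[1:0:0],\quad a_2=[0:1:0],\quad a_3=[0:0:1],\quad a_4=[1:1:1].
\]
Here $L_{0j}$ is the exceptional curve above $a_j=a_{0j}$, and $L_{ij}$ is the line $a_ka_l$ when $\{i,j,k,l\}=\{1,2,3,4\}$.

The group $\Aut(Z)$ acts faithfully on the intersection graph of the ten curves, whose symmetry group is $\Sym_5$. It contains the group $\Sym_4\subset H$ of linear maps permuting the $a_j$. It also contains $\sigma$, which acts as the transposition $(0\,4)$. Hence $\Aut(Z)=\Sym_5$, and this subgroup of $G$ permutes the five planes in the natural way. Since $H$ is transitive on ordered quadruples in general position, $G$ is transitive on ordered quintets.

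\subsection{Four tori}

For $1\leq i\leq 4$, let $T_i\subset H$ be the group of linear maps fixing each of the three points $a_j$, $j\neq i$. It is isomorphic to $(\kk^*)^2$, so it is divisible. The involution $\sigma$ conjugates every element of the diagonal torus $T_4$ to its inverse. Conjugating by $\Sym_4$, we see that the transposition $\sigma_i=(0\,i)$ satisfies
\begin{equation}\label{eq:invert}
\sigma_i\,t\,\sigma_i=t^{-1}\qquad\text{for all }t\in T_i .
\end{equation}
In particular $T_i$ fixes both $\Pi_0$ and $\Pi_i$. Let $H_{a}$ be the stabilizer in $H$ of a point $a\in\PP^2(\kk)$.

\begin{lem}\label{lem:tori}
The tori $T_2,T_3,T_4$ generate $H_{a_1}$, and the four tori generate $H$.
\end{lem}

\begin{proof}
Let $U_{ij}$ be the group of elementary matrices with off-diagonal entry in position $(i,j)$. The torus $T_3$ consists of the classes of the matrices
\[
\begin{pmatrix}\alpha&0&\gamma-\alpha\\0&\beta&\gamma-\beta\\0&0&\gamma\end{pmatrix},\qquad\alpha,\beta,\gamma\in\kk^*.
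\]
Taking $\beta=\gamma\neq\alpha$ and multiplying by a diagonal matrix, we find a non trivial element of $U_{13}$ in $\langle T_3,T_4\rangle$. Its conjugates under $T_4$ give the whole of $U_{13}$. By symmetry, $\langle T_j,T_4\rangle$ contains $U_{ij}$ for all $i\neq j$ in $\{1,2,3\}$.

Now $T_2,T_3,T_4$ fix $a_1$, and $H_{a_1}$ is generated by $T_4$, $U_{12}$, $U_{32}$, $U_{13}$, $U_{23}$. The six groups $U_{ij}$ and $T_4$ generate $H$.
\end{proof}

\section{Median spaces of finite rank}\label{sec:median}

\subsection{Basic definitions}

We refer to \cite[\S2]{Fio1} for this paragraph. A metric space $X$ is {\bf median} if for all $x,y,z$ there is a unique point $m(x,y,z)$ which lies metrically between any two of them. A subset is convex if it contains every point lying between two of its points. A {\bf halfspace} is a non empty convex subset $\h$ whose complement $\h^*$ is non empty and convex.

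Two distinct points are always separated by a halfspace. The point $m(x,y,z)$ is in $\h$ if and only if at least two of $x,y,z$ are. Two halfspaces are {\bf transverse} if each of them, and its complement, meets both the other and its complement. The {\bf rank} of $X$ is the maximal number of pairwise transverse halfspaces.

Let $X$ be complete, of finite rank $n$. We use the following results.
\begin{enumerate}[(M1)]
\item The space $X$ embeds isometrically in a complete and connected median space of rank $n$, to which every isometric action on $X$ extends \cite[\S2]{Fio1}.
\item If $X$ is connected, then it is geodesic, and it carries a bi-Lipschitz equivalent CAT(0) metric which is invariant under all isometries \cite{Bow}. So a group with bounded orbits has a fixed point.
\item Every point has a unique nearest point in each non empty closed convex subset \cite[\S2.1]{Fio1}.
\item If $\h_1\supsetneq\dots\supsetneq\h_k$ are halfspaces and $\overline{\h_1^*}\cap\overline{\h_k}\neq\emptyset$, then $k\leq 2n$ \cite[Proposition B]{Fio2}.
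\end{enumerate}

\subsection{Two lemmas}

\begin{lem}\label{lem:T}
If $H$ acts by isometries on a median space, of any rank, then its finitely generated subgroups have bounded orbits.
\end{lem}

\begin{proof}
We argue as in \cite[Appendix A]{CL}. Since $H$ is generated by elementary matrices, a finitely generated subgroup lies in the image of the elementary group $\EL_3(R)$ for some finitely generated ring $R\subset\kk$. This group has Property (T) (see \cite{EJ}). Every action of a group with Property (T) on a median space has bounded orbits \cite{CDH}.
\end{proof}

\begin{lem}\label{lem:power}
Let $X$ be a complete and connected median space of rank $n$. Let $t$ be an isometry fixing two points $x$ and $y$. If a halfspace $\h$ contains $y$ but not $x$, then $t^{n!}\h=\h$.
\end{lem}

\begin{proof}
Suppose that $s\h\subsetneq\h$ for some $s\in\langle t\rangle$. Let $z$ be the point of $\overline{\h}$ nearest to $x$. The point $sz$ lies in $\overline{\h}$ and is at the same distance from $x$, so $sz=z$ by (M3). Therefore $z\in\overline{s^j\h}$ for all $j$.

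We also have $z\in\overline{\h^*}$: either $z=x$, or a geodesic from $x$ to $z$ stays in $\h^*$ until it reaches $z$. The infinite chain $\h\supsetneq s\h\supsetneq s^2\h\supsetneq\cdots$ now contradicts (M4).

So two distinct halfspaces in the $\langle t\rangle$-orbit of $\h$ are never nested. They both contain $y$ and miss $x$, hence they are transverse. The orbit thus has at most $n$ elements.
\end{proof}

\subsection{Proof of the Main Theorem}\label{par:main}

By (M1) we may assume that $X$ is connected. Let $n$ be its rank. By the Noether--Castelnuovo theorem it is enough, given a finite set $F\subset H$, to find a point fixed by $F$ and $\sigma$.

\medskip
{\sl Choice of a base point.--}
Let $\tau\in\Sym_4$ be the transposition $(1\,2)$. Choose $g_0,\dots,g_n\in H$ such that the points $g_i(a_1)$ are distinct. Since $H$ is $2$-transitive on $\PP^2(\kk)$, for $i\neq j$ we can write
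\begin{equation}\label{eq:uv}
g_i^{-1}g_j=u_{ij}\,\tau\,v_{ij},\qquad u_{ij},v_{ij}\in H_{a_1}.
\end{equation}
By Lemma~\ref{lem:tori} there are finite sets $D_l\subset T_l$ such that
\[
F\subset\langle D_1,D_2,D_3,D_4\rangle\qquad\text{and}\qquad u_{ij},v_{ij}\in\langle D_2,D_3,D_4\rangle\ \text{ for all }i\neq j .
\]
For each element of $D_l$, choose an $n!$-th root in $T_l$. These roots and $\Sym_4$ generate a finitely generated subgroup of $H$, which contains $F$. By Lemma~\ref{lem:T} and (M2), it fixes a point $o_0\in X$.

Set $o_l=\sigma_lo_0$ for $1\leq l\leq4$. Since $\Sym_4$ fixes $o_0$, we have $\gamma o_i=o_{\gamma(i)}$ for all $\gamma\in\Sym_5$. By \eqref{eq:invert}, the roots chosen in $T_l$ fix $o_l$ as well as $o_0$. Lemma~\ref{lem:power} gives:
\begin{equation}\label{eq:star}
\text{\sl a halfspace containing $o_l$ but not $o_0$ is invariant under $D_l$.}
\end{equation}
Define the {\bf weight} of a halfspace $\h$ as the number of indices $i\in\{0,\dots,4\}$ with $o_i\in\h$.

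\medskip
{\sl No halfspace has weight $2$ or $3$.--}
Otherwise, using complements and the action of $\Sym_5$, we find a halfspace $\h$ which contains $o_2,o_3,o_4$ and misses $o_0,o_1$. Then $\tau\h$ contains $o_1,o_3,o_4$ and misses $o_0,o_2$. The four points $o_0,o_1,o_2,o_3$ show that $\h$ and $\tau\h$ are transverse.

By \eqref{eq:star}, $\h$ is invariant under all the $u_{ij}$ and $v_{ij}$. So, by \eqref{eq:uv}, the halfspace $g_i^{-1}g_j\h=u_{ij}\tau\h$ is transverse to $u_{ij}\h=\h$. The $n+1$ halfspaces $g_0\h,\dots,g_n\h$ are then pairwise transverse, which is impossible in rank $n$.

\medskip
{\sl Conclusion.--}
Let $m=m(o_0,o_1,o_2)$. All weights belong to $\{0,1,4,5\}$, so a halfspace contains $m$ if and only if its weight is at least $4$. This condition is invariant under $\Sym_5$, and halfspaces separate points. Hence $\Sym_5$ fixes $m$, and in particular $\sigma m=m$.

Let $\mathcal W$ be the set of halfspaces which contain $m$ but not $o_0$. Each of them contains $o_1,\dots,o_4$, so it is invariant under $F$ by \eqref{eq:star}. On the other hand, an element $f\in F$ fixes $o_0$, so it maps $\mathcal W$ onto the set of halfspaces which contain $fm$ but not $o_0$. These two sets are therefore equal. No halfspace separates $m$ from $fm$, and $fm=m$. \qed

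\part{Marked points and cube complexes}

\section{The Noether--Castelnuovo theorem with a marked point}\label{sec:noether}

Fix a point $p\in\Pts$. The goal of this section is the following statement.

\begin{pro}\label{pro:marked}
If $p$ is a proper point of two planes $\Pi$ and $\Pi'$, then they are joined by a chain of neighbors on each of which $p$ is a proper point.
\end{pro}

Let $\Gr_p$ be the graph whose vertices are the planes $\Pi$ with $p\in\B(\Pi)$, and whose edges join neighbors. We first show that $\Gr_p$ is connected. We then modify a path in $\Gr_p$ until $p$ is proper all along it.

\subsection{The graph $\Gr_p$ is connected}

A {\bf ruled model} is a model isomorphic to a Hirzebruch surface $\F_n$, together with a ruling. The elementary transformation at a point $x$ blows up $x$ and contracts the strict transform of its fiber. It turns $\F_n$ into $\F_{n-1}$ if $n\geq1$ and $x$ is off the negative section, and into $\F_{n+1}$ otherwise. Elementary transformations in distinct fibers commute.

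For $S\simeq\F_1$, let $\bar S$ be the plane obtained by contracting the negative section to a point $s$. We shall use the following classical observation.

\begin{enumerate}
\item[$(\ast)$] {\sl Let $x,v\in S$ lie in distinct fibers and off the negative section. Then the elementary transformations at $x$ and $v$ produce a model $S'\simeq\F_1$, and $\bar S'=\bar S[s,x,v]$.}
\end{enumerate}
Indeed the two contracted fibers are the lines $sx$ and $sv$, and the negative section of $S'$ is the line $xv$.

\begin{lem}\label{lem:ruled}
Let $S_0,\dots,S_m$ be ruled models, each obtained from the previous one by an elementary transformation. Assume that $p$ lies over all of them, and that $S_0\simeq S_m\simeq\F_1$. Then $\bar S_0$ and $\bar S_m$ are joined by a path in $\Gr_p$.
\end{lem}

\begin{proof}
Write $S_i\simeq\F_{n_i}$. Then $n_i\equiv i+1$ modulo $2$, so $m$ is even. Fix an even integer $N\geq\max n_i$. Remove from the base of the ruling the images of $p$ and of the centers of the transformations. Above the remaining open set, all the $S_i$ are identified.

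Choose successively points $u_1,\dots,u_{N+1}$ above this open set, in distinct fibers, and let $S_i^j$ be obtained from $S_i$ by the elementary transformations at $u_1,\dots,u_j$. We take $u_{j+1}$ off the negative sections of all the $S_i^l$ with $l\leq j$. The point $p$ lies over every $S_i^j$.

As $j$ increases, the index of the Hirzebruch surface $S_i^j$ decreases to $0$ and then alternates between $1$ and $0$. Set
\[
R_i=S_i^N\ \text{ for $i$ even},\qquad R_i=S_i^{N+1}\ \text{ for $i$ odd}.
\]
All terms of the sequence
\[
S_0,\ S_0^2,\ \dots,\ S_0^N=R_0,\ R_1,\ \dots,\ R_m=S_m^N,\ \dots,\ S_m^2,\ S_m
\]
are then isomorphic to $\F_1$. It remains to check that $(\ast)$ applies to any two consecutive terms.

At both ends of the sequence this follows from the choice of the $u_j$. In the middle, let $i$ be even and $i'=i\pm1$. The model $S_{i'}$ is obtained from $S_i$ by the elementary transformation at some point $x$. So $R_{i'}$ is obtained from $R_i$ by the transformations at $x$ and $u_{N+1}$, which lie in distinct fibers. The point $u_{N+1}$ is off the negative section of $R_i$ by construction. So is $x$, because the transformation at $x$ alone turns $R_i$ into $S_{i'}^N\simeq\F_0$.
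\end{proof}

\begin{lem}\label{lem:connected}
The graph $\Gr_p$ is connected.
\end{lem}

\begin{proof}
Let $\Pi,\Pi'$ be two vertices. The Sarkisov algorithm for surfaces (see \cite[\S2.5]{KSC}) gives a sequence $\Pi=S_0,\dots,S_m=\Pi'$ of planes and ruled models, in which each step is one of the following:
\begin{enumerate}[(I)]
\item the blow-up of a point of a plane;
\item an elementary transformation;
\item the contraction of the negative section of $\F_1$;
\item the exchange of the two rulings of $\F_0$.
\end{enumerate}
In this algorithm, the point of $S_i$ which is blown up in a step (I) or (II) is a base point of $S_i\dashrightarrow\Pi'$. Since $p$ lies over $\Pi'$, it is never blown up. Hence $p$ lies over all the $S_i$.

Consider a step (IV), and choose a point $u\in\F_0$ distinct from the image of $p$. For each of the two rulings, the elementary transformation at $u$ gives a model $\F_1$. Both contract to the same plane, and $p$ lies over all these models. So we can replace this step by four steps of types (II), (III), (I), (II).

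Once this is done, the planes of the sequence cut it into pieces to which Lemma~\ref{lem:ruled} applies.
\end{proof}

\subsection{Lowering the height}

If $p$ lies over $S$, its {\bf height} $h(S)$ is the number of successive blow-ups of the image of $p$ needed to make $p$ a proper point. So $h(S)=0$ if and only if $p\in S$.

Let $\Pi$ and $\Pi'=\Pi[x,y,z]$ be adjacent in $\Gr_p$. Let $Y$ be the blow-up of $\Pi$ at $x,y,z$, and let $q$ be the image of $p$ in $Y$. The $(-1)$-curves of $Y$ form a hexagon, whose sides are alternately contracted in $\Pi$ and in $\Pi'$. We have $h(\Pi)=h(Y)+1$ if $q$ is on a side contracted in $\Pi$, and $h(\Pi)=h(Y)$ otherwise. The same holds for $\Pi'$. Therefore
\begin{equation}\label{eq:height}
\begin{cases}
h(\Pi)=h(\Pi')&\text{if $q$ is off the hexagon, or is one of its vertices,}\\
|h(\Pi)-h(\Pi')|=1&\text{otherwise.}
\end{cases}
\end{equation}
In particular, a proper point of $\Pi$ is a proper point of $\Pi'$ if and only if it is off the sides of the triangle $xyz$.

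Assume now that $h(\Pi)\geq1$. Then $p$ determines a point $p_0\in\Pi$ and a tangent direction at $p_0$, hence a line $\ell$ through $p_0$. A {\bf lower neighbor} of $\Pi$ is an adjacent vertex of height $h(\Pi)-1$. By the previous discussion, the lower neighbors are exactly the planes
\[
\Pi[p_0,b,c],\qquad b,c\notin\ell,\quad p_0,b,c\text{ not collinear}.
\]
They always exist. It follows that every element of $\Pts$ is a proper point of some plane.

\begin{lem}\label{lem:lower}
Let $\Pi$ be a vertex of $\Gr_p$ with $h(\Pi)\geq1$.
\begin{enumerate}
\item Any two lower neighbors of $\Pi$ are joined by a path made of lower neighbors of $\Pi$.
\item If $\Pi'$ is adjacent to $\Pi$ and has the same height, then $\Pi$ and $\Pi'$ have a common lower neighbor.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let the two lower neighbors be given by the pairs $\{b,c\}$ and $\{b',c'\}$. Choose two general points $d,d'\in\Pi$. By Lemma~\ref{lem:triangle}, the pairs
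\[
\{b,c\},\quad\{b,d\},\quad\{d',d\},\quad\{b',d\},\quad\{b',c'\}
\]
define a path of lower neighbors.

(2) Write $\Pi'=\Pi[x,y,z]$, and distinguish two cases according to \eqref{eq:height}.

If $q$ is off the hexagon, the points $p_0,x,y,z$ are in general position. The line $\ell$ contains at most one of $x,y,z$, so we may assume that $x,y\notin\ell$. Then $\Pi[p_0,x,y]$ is a lower neighbor of $\Pi$, and it is adjacent to $\Pi'$ by Lemma~\ref{lem:triangle}.

If $q$ is a vertex of the hexagon, we may assume that $p_0=x$ and that $\ell$ is the line $xy$. For a general point $c$, the plane $\Pi[x,z,c]$ is a lower neighbor of $\Pi$. Again it is adjacent to $\Pi'$ by Lemma~\ref{lem:triangle}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:marked}]
Lemma~\ref{lem:connected} gives a path from $\Pi$ to $\Pi'$ in $\Gr_p$. Its ends have height $0$. Suppose that the maximal height $h$ along it is positive.

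By Lemma~\ref{lem:lower}(2), we can insert a vertex of height $h-1$ between any two consecutive vertices of height $h$. Each vertex of height $h$ is now preceded and followed by lower neighbors, so we can bypass it by Lemma~\ref{lem:lower}(1). The maximal height has dropped, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Here $p=a_4$. The group in the statement is the stabilizer $G_p$ of $p\in\Pts$, and it contains $K=\langle H_p,\sigma\rangle$. A neighbor of $\Pi_0$ on which $p$ is proper is of the form $\Pi_0[x,y,z]$, with $x,y,z,p$ in general position. So it equals $g\sigma\Pi_0$ for some $g\in H_p$.

By Proposition~\ref{pro:marked}, $K$ is therefore transitive on the planes which contain $p$. It also contains $H_p$, the stabilizer of $\Pi_0$ in $G_p$. Hence $K=G_p$.
\end{proof}

\section{Cocycles and cube complexes}\label{sec:cocycles}

\subsection{Cocycles on a quintet}\label{par:types}

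Set $M=\Lambda[\Omega]$. A cocycle $c\colon G\to M$ vanishing on $H$ is the same as an equivariant function $\delta$ on pairs of planes, with values in $M$, such that
\[
\delta(\Pi,\Pi')+\delta(\Pi',\Pi'')=\delta(\Pi,\Pi'').
\]
The correspondence is $\delta(f\Pi_0,g\Pi_0)=c(g)-c(f)$.

Fix a quintet $(\Pi_i)$. Each $\omega\in\Omega$ defines a function $u_\omega\colon\{0,\dots,4\}\to\Lambda$, up to an additive constant, by
\[
u_\omega(j)-u_\omega(i)=\delta(\Pi_i,\Pi_j)(\omega).
\]
If $I$ is a set of one or two indices, we say that $\omega$ has {\bf type} $I$ when $u_\omega$ is constant on $I$ and on its complement, with two different values.

\begin{lem}\label{lem:types}
If $u_\omega$ is not constant, one of the following holds.
\begin{enumerate}
\item The element $\omega$ has type $\{i\}$ and is fixed by $\Aut(\Pi_i)$.
\item It has type $\{i,j\}$ and is fixed by the stabilizer of $a_{ij}$ in $\Aut(\Pi_i)$.
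\end{enumerate}
\end{lem}

\begin{proof}
Since $G$ is transitive on ordered quintets, we may work with the standard quintet and permute the indices at will. The torus $T_l$ fixes $\Pi_0$ and $\Pi_l$, so it permutes the finite support of $\delta(\Pi_0,\Pi_l)$. Being divisible, it fixes this support pointwise. Thus $T_l$ fixes $\omega$ whenever $u_\omega(l)\neq u_\omega(0)$.

Suppose that some value of $u_\omega$ is taken only once, say at $0$. By Lemma~\ref{lem:tori}, $\omega$ is fixed by $H$. In particular it is fixed by $\Sym_4$, so $u_\omega$ is constant on $\{1,2,3,4\}$.

Otherwise each value is taken at least twice, and we may assume that $\omega$ has type $\{0,1\}$. Then $\omega$ is fixed by $T_2,T_3,T_4$, hence by $H_{a_1}$.
\end{proof}

\subsection{Proof of Theorem B}\label{par:proofB}

{\sl Removing the types $\{i\}$.--}
Given a plane $\Pi$, choose a neighbor $\Pi'$. Let $\psi(\Pi)\in M$ be equal to $\delta(\Pi,\Pi')$ on the fixed points of $\Aut(\Pi)$ in $\Omega$, and to $0$ elsewhere. This does not depend on $\Pi'$, because $\Aut(\Pi)$ is transitive on the neighbors of $\Pi$. So $\psi$ is equivariant. Consider the new cocycle
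\[
\delta'(\Pi,\Pi')=\delta(\Pi,\Pi')-\psi(\Pi)+\psi(\Pi').
\]
On a quintet, this replaces $u_\omega(i)$ by $u_\omega(i)+\psi(\Pi_i)(\omega)$. By Lemma~\ref{lem:types}, $\psi(\Pi_i)(\omega)$ is non zero exactly when $\omega$ has type $\{i\}$, and it then equals $u_\omega(j)-u_\omega(i)$ for all $j\neq i$. Hence the functions $u_\omega$ of type $\{i\}$ become constant, and the others do not change.

\medskip
{\sl The types $\{i,j\}$.--}
For a quintet, define $\varphi_{ij}=\varphi_{ji}\in M$ by
\[
\varphi_{ij}(\omega)=
\begin{cases}
u_\omega(l)-u_\omega(i),\ \text{ for any }l\notin\{i,j\},&\text{if $\omega$ has type $\{i,j\}$,}\\
0&\text{otherwise.}
\end{cases}
\]
Evaluating at each $\omega$, we find
\begin{equation}\label{eq:edge}
\delta'(\Pi_i,\Pi_j)=\sum_{l\neq i,j}\varphi_{il}-\sum_{l\neq i,j}\varphi_{jl}.
\end{equation}

For the standard quintet, $\varphi_{01}$ is $H_{a_1}$-invariant by Lemma~\ref{lem:types}. So there is a unique equivariant map $(\Pi,a)\mapsto\varphi(\Pi,a)\in M$, defined on pairs made of a plane and a proper point of it, with $\varphi(\Pi_0,a_1)=\varphi_{01}$. By equivariance and transitivity, $\varphi(\Pi_i,a_{ij})=\varphi_{ij}$ in every quintet.

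\medskip
{\sl The element $\varphi(\Pi,a)$ does not depend on $\Pi$.--}
Suppose that $a$ is a proper point of two neighbors $\Pi$ and $\Pi'=\Pi[x,y,z]$. Then $x,y,z,a$ are in general position. They define a quintet in which $\Pi=\Pi_i$, $\Pi'=\Pi_j$ and $a=a_{ij}=a_{ji}$. Therefore
\[
\varphi(\Pi,a)=\varphi_{ij}=\varphi_{ji}=\varphi(\Pi',a).
\]
By Proposition~\ref{pro:marked}, the same equality holds for any two planes containing $a$. Every element of $\Pts$ belongs to some plane, so we obtain an equivariant map $\varphi\colon\Pts\to M$.

\medskip
{\sl Conclusion.--}
We claim that for all planes $\Pi,\Pi'$,
\begin{equation}\label{eq:formula}
\delta'(\Pi,\Pi')=\sum_{p\in\Pts}\bigl(1_{\B(\Pi)}(p)-1_{\B(\Pi')}(p)\bigr)\varphi(p).
\end{equation}
The sum is finite, and it defines a cocycle for any equivariant map $\varphi$; this gives the converse statement in Theorem~B. Two neighbors always belong to a common quintet, so for them \eqref{eq:formula} follows from \eqref{eq:quintet} and \eqref{eq:edge}. Since any two planes are joined by a chain of neighbors, the claim follows.

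Applying it to $(\Pi_0,f\Pi_0)$ and using \eqref{eq:base}, we get Theorem~B with $w=\psi(\Pi_0)$. \qed

\subsection{Proof of Theorem A}

We use the standard properties of hyperplanes in CAT(0) cube complexes (see \cite[\S2]{Lon}). Let $\Omega$ be the set of hyperplanes of $X$, and $\Lambda=\Z/2\Z$. Then $M$ is the group of finite sets of hyperplanes, under symmetric difference.

Let $o_0$ be a vertex fixed by $H$. Define $\delta(f\Pi_0,g\Pi_0)$ as the set of hyperplanes separating $fo_0$ from $go_0$. This is a cocycle, and we keep the notation of \S\ref{par:proofB}, with the standard quintet.

\medskip
{\sl The vertex $o$.--}
Set $o_l=\sigma_lo_0$, and let $o$ be the combinatorial projection of $o_0$ on the convex hull of $\{o_1,\dots,o_4\}$. The hyperplanes separating $o_0$ from $o$ are those separating $o_0$ from all of $o_1,\dots,o_4$. They are the hyperplanes of type $\{0\}$, that is, the elements of $\psi(\Pi_0)$.

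The group $H$ fixes $o_0$ and each of these hyperplanes, so it fixes $o$. Moreover, the set of hyperplanes separating $fo$ from $go$ is $\delta'(f\Pi_0,g\Pi_0)$. From now on we assume that $o_0=o$. Then $\delta=\delta'$, and no hyperplane has type $\{i\}$.

\medskip
{\sl Assertions (1) and (2).--}
Since $G$ is transitive on $\Pts$, all the sets $\varphi(p)$ have the same cardinality $r$. By \eqref{eq:formula},
\[
\dist(o,fo)\leq r\bigl(b(f^{-1})+b(f)\bigr)=2r\,b(f).
\]
For $f=\sigma$, the six sets in \eqref{eq:edge} are disjoint because their elements have different types. So $\dist(o,\sigma o)=6r$.

If $S$ is a model, $\B(S)$ is invariant under $\Aut(S)$. Hence, for all $f\in\Aut(S)$,
\[
2b(f)=|\B(\Pi_0)\,\triangle\,f\B(\Pi_0)|\leq2\,|\B(\Pi_0)\,\triangle\,\B(S)|<\infty .
\]
This bound does not depend on $f$, so (2) follows from (1).

\medskip
{\sl Assertion (3).--}
Assume $r>0$. Among the $r$ hyperplanes of type $\{0,1\}$, choose $\omega$ such that its side $\h$ containing $o_2,o_3,o_4$ is maximal for inclusion.

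We claim that $\omega$ is dual to an edge at $o$. If not, some hyperplane $\omega'$ separates $o$ from the carrier of $\omega$. Its side not containing $o$ strictly contains $\h$, so $\omega'$ separates $o_0$ from $o_2,o_3,o_4$. Since $\omega'$ cannot have type $\{0\}$, it has type $\{0,1\}$. This contradicts the maximality of $\h$.

The hyperplane $\omega$ is fixed by $H_{a_1}$, so for $g\in H$ the hyperplane $g\omega$ depends only on the point $g(a_1)$. As in \S\ref{par:main}, $\omega$ is transverse to $\tau\omega$. By $2$-transitivity we get a family of pairwise transverse hyperplanes, indexed by $\PP^2(\kk)$, all dual to edges at $o$. Every finite set of these edges spans a cube. \qed

\section{Complements}\label{sec:complements}

\subsection{Locally finite complexes}

Genevois, Lonjou and Urech point out that a drawback of the blow-up complex is its lack of local compactness, and they construct a locally compact substitute over finite fields \cite{GLU}. Over most algebraically closed fields there is no substitute of this kind, in any dimension. The obstruction lies in $H$ and is probably known to experts.

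\begin{pro}
Assume that $\kk$ is not algebraic over a finite field. Then every action of $G$ on a locally finite CAT(0) cube complex is trivial.
\end{pro}

\begin{proof}
Let $e(a)\in U_{12}$ be the elementary matrix with entry $a$. Fix a vertex $v$, and let $A$ be the additive group of all $a\in\kk$ such that $e(a)$ fixes $v$.

Let $R\subset\kk$ be a finitely generated ring. The orbit of $v$ under $\EL_3(R)$ is bounded by Lemma~\ref{lem:T}, hence finite. The elements $a\in R$ such that $e(a)$ acts trivially on this orbit form a subgroup $I_R\subset A$ of finite index in $R$. It is an ideal, by the commutation relations between elementary matrices.

By assumption $\kk$ contains an infinite finitely generated ring $R$. Choose $m\neq0$ in $I_R$, and set $R'=R[1/m]$. As $m$ is invertible in the finite ring $R'/I_{R'}$, we have $m^j-1\in I_{R'}$ for some $j\geq1$. Since $m^j\in I_R$, we get $1\in A$.

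Thus $e(1)$ fixes every vertex. The group $H$ is simple, so it acts trivially. Finally $\sigma$ is conjugate in $\Sym_5$ to $\tau\in H$, so $G$ acts trivially.
\end{proof}

\subsection{The hypothesis of Theorem A}\label{par:hyp}

When $\kk=\C$, the group $H$ has bounded orbits as soon as the function $g\mapsto\dist(v,gv)$ is Haar measurable on $H$, for some vertex $v$. Indeed, by Steinhaus' theorem this function is then bounded on a neighborhood of the identity. For each $U_{ij}$ there is a diagonal matrix whose powers conjugate every element of $U_{ij}$ into that neighborhood, and this matrix has bounded orbits by Lemma~\ref{lem:T}. So the groups $U_{ij}$ have bounded orbits. It remains to note that every element of $H$ is a product of a bounded number of elementary matrices.

Without such an assumption $H$ may be unbounded, as in the actions on trees coming from chains of subfields. The Main Theorem covers all these actions in finite dimension. In infinite dimension our argument does not, and we leave the following question open.

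\begin{que}
Let $G$ act on an arbitrary CAT(0) cube complex, and let $\Gamma\subset G$ be finitely generated. Do there exist a vertex $o$ and a constant $C$ such that $\dist(o,fo)\leq C\,(b(f)+1)$ for all $f\in\Gamma$?
\end{que}

\begin{thebibliography}{99}

\bibitem{BLZ}
J.~Blanc, S.~Lamy, and S.~Zimmermann.
Quotients of higher-dimensional Cremona groups.
{\em Acta Math.}, 226:211--318, 2021.

\bibitem{Bow}
B.~H. Bowditch.
Some properties of median metric spaces.
{\em Groups Geom. Dyn.}, 10:279--317, 2016.

\bibitem{Can}
S.~Cantat.
Sur les groupes de transformations birationnelles des surfaces.
{\em Ann. of Math. (2)}, 174:299--340, 2011.

\bibitem{CC}
S.~Cantat and Y.~de Cornulier.
Commensurating actions of birational groups and groups of pseudo-automorphisms.
{\em J. \'Ec. polytech. Math.}, 6:767--809, 2019.

\bibitem{CL}
S.~Cantat and S.~Lamy.
Normal subgroups in the Cremona group. With an appendix by Y.~de Cornulier.
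{\em Acta Math.}, 210:31--94, 2013.

\bibitem{CDH}
I.~Chatterji, C.~Dru\c{t}u, and F.~Haglund.
Kazhdan and Haagerup properties from the median viewpoint.
{\em Adv. Math.}, 225:882--921, 2010.

\bibitem{EJ}
M.~Ershov and A.~Jaikin-Zapirain.
Property (T) for noncommutative universal lattices.
{\em Invent. Math.}, 179:303--347, 2010.

\bibitem{Fio1}
E.~Fioravanti.
The Tits alternative for finite rank median spaces.
{\em Enseign. Math.}, 64:89--126, 2018.

\bibitem{Fio2}
E.~Fioravanti.
Roller boundaries for median spaces and algebras.
{\em Algebr. Geom. Topol.}, 20:1325--1370, 2020.

\bibitem{Gen}
A.~Genevois.
Examples of cubulable groups with fixed-point properties.
arXiv:2311.12402, 2023.

\bibitem{GLU}
A.~Genevois, A.~Lonjou, and C.~Urech.
Cremona groups over finite fields, Neretin groups, and non-positively curved cube complexes.
{\em Int. Math. Res. Not.}, 2024. arXiv:2110.14605.

\bibitem{Ger}
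V.~Gerasimov.
Fixed-point-free actions on cubings.
{\em Siberian Adv. Math.}, 8:36--58, 1998.

\bibitem{HZ}
I.~Hed\'en and S.~Zimmermann.
The decomposition group of a line in the plane.
{\em Proc. Amer. Math. Soc.}, 145:3665--3680, 2017.

\bibitem{KSC}
J.~Koll\'ar, K.~E. Smith, and A.~Corti.
{\em Rational and Nearly Rational Varieties}.
Cambridge University Press, 2004.

\bibitem{LZ}
S.~Lamy and S.~Zimmermann.
Signature morphisms from the Cremona group over a non-closed field.
{\em J. Eur. Math. Soc.}, 22:3133--3173, 2020.

\bibitem{Lon}
A.~Lonjou.
Survey on Cremona groups from a median geometric point of view.
arXiv:2510.10838, 2025.

\bibitem{LU}
A.~Lonjou and C.~Urech.
Actions of Cremona groups on CAT(0) cube complexes.
{\em Duke Math. J.}, 170:3703--3743, 2021.

\end{thebibliography}

\end{document}
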